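\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,esint,geometry}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ess}{\lambda_{\mathrm{ess}}}
\newcommand{\meas}{\mathfrak{m}}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Lower Ricci bounds and fast volume decay]{On the ends of manifolds with a lower Ricci curvature bound and fast volume decay}
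\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the rate of volume decay beyond which an open $n$-manifold with $\Ric\ge-(n-1)$ must have finitely many ends and a finitely generated fundamental group. The threshold is $\sqrt{(n-1)(n-2)}$, and both conclusions fail at every smaller rate. As a consequence, both conclusions hold when the volume is finite and the bottom of the essential spectrum exceeds $(n-1)(n-2)/4$. The cusp counting theorem of Li and Wang requires the extremal constant $(n-1)^2/4$. The proofs rest on a sharp refinement of Bishop--Gromov comparison that takes into account the dimension to which a ball is collapsed. We derive it from a variation formula for the diagonal of the heat kernel which is uniform over all small scales.
\end{abstract}

\maketitle
\tableofcontents
\parskip=5pt plus 0.5pt

\section{Introduction}

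Nonnegative Ricci curvature prevents an open (complete, connected, noncompact) manifold from having finite volume \cite{Yau76}. The bound $\Ric\ge-(n-1)$ allows finite volume, but it limits how quickly the volume can decay. Write $V(x)=\vol B_1(x)$. Bishop--Gromov comparison gives
\begin{equation}\label{eq:BG}
V(p)\le C(n)\,e^{(n-1)d(p,q)}\,V(q),
\end{equation}
and hyperbolic cusps attain this exponent.

\begin{defn}\label{def:decay}
An open manifold $M$ has \emph{volume decay of rate $\kappa>0$}, with constant $\Lambda\ge1$ at $o\in M$, if
$$V(x)\le\Lambda\,e^{-\kappa d(o,x)}\,V(o)\quad\text{for all }x\in M.$$
\end{defn}

This holds, for instance, when $\vol(M\setminus B_r(o))=O(e^{-\kappa r})$.

The extremal rate $\kappa=n-1$ has been studied from two directions. Sormani \cite{Sor98} investigated Busemann functions on manifolds whose volume growth is the least permitted by a lower Ricci bound. Li and Wang \cite{LW01,LW02} related volume decay to the spectrum of the Laplacian. In \cite{LW10}, they bounded the number of ends of a finite volume manifold with $\Ric\ge-(n-1)$ in terms of $\vol(M)/V(o)$, provided that the spectral gap
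$$\mu_1(M)=\inf\Big\{\int|\nabla\phi|^2\ :\ \int\phi=0,\ \int\phi^2=1\Big\}$$
is at least $(n-1)^2/4$. See \cite{DKS18} for weighted and nonlinear versions. These counts compare the total volume at distance $r$ with the volume $ce^{-(n-1)r}$ that \eqref{eq:BG} guarantees to each end. At any slower rate of decay, this comparison allows exponentially many branches. It therefore leaves open whether finiteness survives below the extremal rate, and if so, how far.

In this paper, we find the exact threshold for the decay rate. We assume $n\ge3$ throughout.

\begin{mainthm}\label{thm:A}
Let $M^n$ be an open manifold with $\Ric\ge-(n-1)$ and volume decay of rate
$$\kappa>\sqrt{(n-1)(n-2)},$$
with constant $\Lambda$. Then:\\
(1) $M$ has at most $C\Lambda^C$ ends, where $C=C(n,\kappa)$;\\
(2) each end contains a ray $\gamma$ such that $d(x,\gamma)\to0$ as $x\to\infty$ in that end;\\
(3) $\pi_1(M)$ is finitely generated.\\
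Conversely, for every $0<\kappa<\sqrt{(n-1)(n-2)}$, there is an open $n$-manifold with $\Ric\ge-(n-1)$ and $\vol(M\setminus B_r(o))=O(e^{-\kappa r})$ that has infinitely many ends and an infinitely generated fundamental group.
\end{mainthm}

Let $\ess(M)$ denote the bottom of the essential spectrum of $-\Delta$.

\begin{mainthm}\label{thm:B}
Let $M^n$ be an open manifold with $\Ric\ge-(n-1)$ and finite volume. If
$$\ess(M)>\frac{(n-1)(n-2)}4,$$
then $M$ has finitely many ends and satisfies (2) and (3) of Theorem \ref{thm:A}. If $\mu_1(M)\ge\lambda>(n-1)(n-2)/4$, then for every $o\in M$ the number of ends is at most $C(\vol(M)/V(o))^C$, where $C=C(n,\lambda)$.
\end{mainthm}

\begin{rems}
(1) Neither theorem assumes a sectional curvature bound or any noncollapsing of covering spaces.\\
(2) Theorem \ref{thm:A} makes no assertion at the single value $\kappa=\sqrt{(n-1)(n-2)}$. We do not optimize the exponent $C$ in the count of ends.\\
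(3) The constant in Theorem \ref{thm:B} is optimal for conclusion (2); see Example \ref{ex:model}. We do not prove that it is optimal for the other conclusions.
\end{rems}

\begin{quest}
Are there finite volume $n$-manifolds with $\Ric\ge-(n-1)$, infinitely many ends, and $\ess$ arbitrarily close to $(n-1)(n-2)/4$?
\end{quest}

We now describe the proof. Its main component improves \eqref{eq:BG} when the geometry near $q$ has more than one noncollapsed direction. We set
$$\theta_k=\sqrt{(n-1)(n-k)}.$$

\begin{thm}[Comparison Theorem]\label{thm:comparison}
Let $(M_i^n,q_i)$ be complete manifolds with $\Ric\ge-(n-1)$ that converge, with renormalized measures, to a limit space of rectifiable dimension $k\ge1$. For every $\epsilon>0$, there is a constant $C_*$, independent of $i$, such that for all large $i$ and all $p\in M_i$,
$$V(p)\le C_*\,e^{(\theta_k+\epsilon)d(p,q_i)}\,V(q_i).$$
\end{thm}

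The exponent $\theta_k$ is sharp for every $k$ (Example \ref{ex:model}). The point $p$ may be arbitrarily far from $q_i$, and nothing is assumed about the dimension near $p$ or along the way. Under the hypothesis of Theorem \ref{thm:A}, it follows that all limits at infinity are one-dimensional. This prevents branching, and an argument of Sormani \cite{Sor00} gives finite generation.

To see where $\theta_k$ comes from, consider a metric $dt^2+\sum_{j=1}^{n-1}e^{-2\beta_jt}dx_j^2$ with periodic $x_j$. The radial Ricci bound reads $\sum\beta_j^2\le n-1$. If $k-1$ of the $\beta_j$ vanish, then $\sum\beta_j\le\theta_k$. The difficulty in general is that a direction may collapse to an arbitrarily small scale between $p$ and $q_i$ and then open up again. We need to follow it through all scales without losing the sharp constant.

For this we use the heat kernel $H_t$. For $t\in(0,1]$, put
$$\ell_t(x)=\log H_t(x,x),\qquad \nu_t(x)=-2t\,\partial_t\ell_t(x).$$
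Up to a bounded error, $\ell_t(x)$ equals $-\log\vol B_{\sqrt t}(x)$, and $\nu_t$ is a dimension at scale $\sqrt t$. Given $L\ge1$, $\sigma\ge0$, and a quantity $F_t$, we denote its average over a window of scales by
$$[F]_\sigma=\frac1L\int_\sigma^{\sigma+L}F_{e^{-2s}}\,ds.$$
Note that $\partial_\sigma[\ell]_\sigma=[\nu]_\sigma$.

\begin{thm}[Variation Theorem]\label{thm:variation}
Let $M^n$ be complete with $\Ric\ge-(n-1)$. There are fields of symmetric endomorphisms $A_t$ of $TM$, $t\in(0,1]$, with $|A_t|\le C(n)$ and the following properties.\\
(1) For every smooth compactly supported vector field $X$,
$$\int\ell_t\,\dv X=\int\langle A_t,\nabla X\rangle.$$
(2) Put $E_t=|A_t^2-A_t|+|\tr A_t+\nu_t-n|$. For all $\epsilon>0$ and $K\ge1$, there is $L=L(n,\epsilon,K)$ such that
$$\int\big[E+|A\nabla\phi|\big]_\sigma\,\rho\le\epsilon$$
for every $\sigma\ge0$, every positive probability density $\rho$ with $K$-Lipschitz logarithm, and every smooth function $\phi$ with $|\nabla\phi|+|\Delta\phi|\le K$.
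\end{thm}

Thus, at most points and most scales, $A_t$ is nearly the projection onto the $n-\nu_t$ collapsed directions. To prove the Comparison Theorem, we move a probability measure from $q_i$ to $p$. At each moment, we measure volume in a window of scales where the average dimension is at least about $k$. The window is selected by a minimization, so that changing it costs nothing.

The closest precedent of Theorem \ref{thm:variation} is the work of Honda \cite{Hon20} and Brena--Gigli--Honda--Zhu \cite{BGHZ23}. They use the heat kernel metrics of \cite{AHPT21} to compare the Laplacian with the trace of the Hessian on a fixed RCD space, letting $t\to0$. Here we need uniformity in both the scale and the space. The moving measures are entropic interpolations, whose second order estimates are due to L\'eonard \cite{Leo17} and Gigli--Tamanini \cite{GT21}.

\noindent\textbf{Organization of the paper.} Section \ref{sec:pre} collects the known results that we use. In Section \ref{sec:comparison}, we prove the Comparison Theorem and deduce Theorems \ref{thm:A} and \ref{thm:B}, assuming the Variation Theorem. The latter is proved in Section \ref{sec:variation}. Appendix \ref{sec:examples} contains the examples.

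\section{Preliminaries}\label{sec:pre}

All manifolds are complete, connected, and $n$-dimensional, with $\Ric\ge-(n-1)$. A constant $C$ depends only on $n$ unless further dependence is indicated. Tensor norms are Hilbert--Schmidt norms, and the metric $g$ is identified with the identity endomorphism. We write $d_x=d(x,\cdot)$ and $V(x,r)=\vol B_r(x)$.

\subsection{Heat kernel estimates}

For $0<t\le2$, let
$$\mathcal G_t(x,y)=V(x,\sqrt t)^{-1}e^{-d(x,y)^2/5t}.$$
For $0<r\le2$ and $a\ge0$, volume comparison gives
\begin{equation}\label{eq:volume}
\frac{V(y,r)}{V(x,r)}\le Ce^{Cd(x,y)/r},\qquad \int e^{-nd_x}\le CV(x),\qquad \int\mathcal G_t(x,y)e^{ad(x,y)/\sqrt t}\,dy\le C(a).
\end{equation}

\begin{thm}[\cite{LY86,Dav97,JLZ16}]\label{thm:heat}
Write $d=d(x,y)$ and let $\eta\in(0,1)$.\\
(1) For $0<t\le2$, we have $H_t(x,y)\ge C^{-1}V(x,\sqrt t)^{-1}e^{-d^2/3t}$ and
$$H_t(x,y)+\sqrt t\,|\nabla H_t(x,y)|+t|\partial_tH_t(x,y)|\le C\mathcal G_t(x,y),$$
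with the gradient taken in either variable.\\
(2) For $t\ge1$, we have $H_t(x,y)\ge V(x)^{-1}\exp\big(-(1+\eta)\frac{d^2}{4t}-C(\eta)t\big)$.\\
(3) Every positive solution of the heat equation on $M\times(0,\infty)$ satisfies
$$|\nabla\log u|^2\le(1+\eta)\,\partial_t\log u+C(\eta)\quad\text{for }t\ge1.$$
\end{thm}

We also use the Bakry--\'Emery estimate $|\nabla e^{t\Delta}u|\le e^{(n-1)t}e^{t\Delta}|\nabla u|$. By the spectral theorem, $t\mapsto\log H_t(x,x)$ is convex and nonincreasing. Together with Theorem \ref{thm:heat}(1), this gives
\begin{equation}\label{eq:ell}
0\le\nu_t\le C,\qquad |\ell_1(x)+\log V(q)|\le C(1+d(x,q)).
\end{equation}
Convexity and the short time asymptotics of $H_t$ imply that $\nu_t(x)\to n$ as $t\to0$, for each fixed $x$.

For $r\le1$, there is a smooth cutoff equal to $1$ on $B_r(x)$ and supported in $B_{2r}(x)$, with gradient and Laplacian bounded by $C(r)$ \cite[Theorem 6.33]{CC96}. There is also an exhausting sequence of compactly supported cutoffs with uniformly bounded gradients and Laplacians \cite[Chapter I, \S4]{SY94}.

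\subsection{Ricci limit spaces}

Every sequence $(M_i,q_i)$, with measures $\meas_i=\vol/V(q_i)$, subconverges in the pointed measured Gromov--Hausdorff sense to a space $(Y,y,\meas)$. Spheres in $Y$ of positive radius have measure zero.

\begin{thm}\label{thm:limit}
(1) \cite{CC97,CN12} There is an integer $0\le k\le n$, the rectifiable dimension of $Y$, such that at $\meas$-almost every point all tangent cones are $\R^k$. We have $k=0$ only if $Y$ is a point.\\
(2) \cite[Theorem 1.1]{KL16} If $k=1$, then $Y$ is a line, a ray, a circle, or a segment.\\
(3) \cite{CC96,BPS21} For $\delta>0$ there is $\delta'>0$ with the following property. If $r\le\delta'$ and $(r^{-1}M,x)$ is $\delta'$-close to $(\R^k,0)$ in the pointed Gromov--Hausdorff sense, then there are harmonic $C$-Lipschitz functions $v^1,\dots,v^k$ on $B_{10r}(x)$ with
$$\fint_{B_{10r}(x)}|\langle\nabla v^a,\nabla v^b\rangle-\delta_{ab}|\le\delta.$$
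\end{thm}

\begin{thm}\label{thm:stability}
Suppose that $(M_i,q_i)\to(\R^k,0)$ and $\Ric_{M_i}\ge-\delta_i\to0$.\\
(1) \cite[Proposition 1.35]{CC97} The limit measure is a multiple of Lebesgue measure.\\
(2) \cite[Theorem 3.3]{AHT18} The heat kernels with respect to $\meas_i$ converge to the limit heat kernel, locally uniformly for positive times.\\
(3) \cite[Section 4]{AH18} Let $\phi_i^1,\dots,\phi_i^m$ be functions on $B_3(q_i)$ that converge uniformly and have uniformly bounded gradients and Laplacians. Then the functions $\langle\nabla\phi_i^a,\nabla\phi_i^b\rangle$ converge strongly in $L^1$ on $B_2(q_i)$ to the corresponding functions of the limits. As they are uniformly bounded, the average over $B_1(q_i)$ of any polynomial in them converges as well.
\end{thm}

\subsection{Loops and the excess estimate}

\begin{thm}\label{thm:loops}
(1) \cite[Halfway Lemma]{Sor00} If $\pi_1(M,o)$ is not finitely generated, then there are geodesic loops at $o$ of lengths $2R_i\to\infty$, each shortest in its homotopy class, whose midpoints are at distance $R_i$ from $o$.\\
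(2) \cite{AG90} Let $q$ be the midpoint of a minimal geodesic of length $2$ with endpoints $y^\pm$. If $d(x,q)\le s\le1/2$, then
$$d(x,y^+)+d(x,y^-)-2\le Cs^{n/(n-1)}.$$
\end{thm}

\section{Volume comparison and the structure of ends}\label{sec:comparison}

In this section we assume Theorem \ref{thm:variation}. Section \ref{subsec:bridge} constructs a curve of measures between two distant points. Section \ref{subsec:comparison} applies the variation formula along this curve. The last two subsections derive Theorems \ref{thm:A} and \ref{thm:B}.

\subsection{Entropic interpolation between distant points}\label{subsec:bridge}

\begin{prop}\label{prop:bridge}
For $\eta\in(0,1/10)$ there is $K=K(n,\eta)\ge1$ with the following property. Let $p,q\in M$ with $R=d(p,q)\ge K$. Then there are $T\in[2,R]$ and functions $f,h$, continuous on $M\times[0,T]$ and smooth on $M\times(0,T)$, such that each $\rho_\tau=e^{f_\tau+h_\tau}$ is a probability density and:\\
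(1) $\partial_\tau\rho=\dv(\rho\nabla(f-h))$ for $0<\tau<T$;\\
(2) $f_\tau,h_\tau$ are $K$-Lipschitz for all $\tau$, and $|\Delta f_\tau|,|\Delta h_\tau|\le K$ for $1\le\tau\le T-1$;\\
(3) $\displaystyle\int_0^T\|\nabla^2(f_\tau-h_\tau)\|_{L^2(\rho_\tau)}\,d\tau\le(1+4\eta)\sqrt{n-1}\,R$;\\
(4) $\int d_q\,\rho_0\le\eta R$, $\int d_p\,\rho_T\le\eta R$, and $\int_{B_1(q)}\rho_0\ge1-\eta$;\\
(5) $e^{2nd_q}\rho$ is bounded on $M\times[0,T]$, and $e^{2nd_q}\partial_\tau\rho$ is bounded on $M\times I$ for compact $I\subset(0,T)$.
\end{prop}

\begin{proof}
We take $b\ge1/\eta$ large in terms of $n,\eta$, then $a\ge2n$ large in terms of $n,\eta,b$, and finally $R$ large in terms of all of these. Set
$$u_t=e^{t\Delta}e^{-ad_q},\qquad w_t=e^{t\Delta}e^{-ad_p},\qquad Z(t)=\int u_tw_0.$$
Then $0<u_t,w_t\le1$ and $Z(t)=\int u_\tau w_{t-\tau}$ for $0\le\tau\le t$.

\textbf{Step 1. Pointwise bounds.} By \eqref{eq:volume} and Theorem \ref{thm:heat}(1), we have $u_t+t|\Delta u_t|\le C(a)u_0$ for $t\le1$. For these $t$, the Bakry--\'Emery estimate gives $|\nabla u_t|\le e^{n-1}a\,u_t$. Theorem \ref{thm:heat}(1) also gives $|\nabla H_1|+|\Delta H_1|\le CH_2$. Hence for $t\ge1$,
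$$|\nabla u_t|+|\Delta u_t|\le Ce^{2\Delta}u_{t-1}=Ce^{t\Delta}u_1\le C(a)u_t.$$
The same bounds hold for $w$. For any $T\ge2$, the functions
$$f_\tau=\log u_\tau,\qquad h_\tau=\log w_{T-\tau}-\log Z(T)$$
therefore satisfy (5), and they satisfy (2) with a constant $K_1=K_1(n,a)$. Property (1) is the identity $w\Delta u-u\Delta w=\dv(w\nabla u-u\nabla w)$.

\textbf{Step 2. Choice of $T$.} Let $v=C\max\{V(p),V(q)\}$, with $C$ chosen so that $v$ bounds both $\int e^{-ad_q/2}$ and $\int e^{-ad_p/2}$. Then $Z\le v$. Integrating Theorem \ref{thm:heat}(2) over $B_1(p)\times B_1(q)$ gives, for $t\ge1$,
$$\log\frac v{Z(t)}\le(1+\eta)\frac{(R+2)^2}{4t}+C(\eta)t+2a.$$
Let $J=[R/b,\,R/(\eta b)]\subset[2,R]$. By the order in which the constants were chosen,
\begin{equation}\label{eq:Z}
0\le\log\frac v{Z(t)}\le(1+2\eta)\frac{bR}4\quad\text{for }t\in J.
\end{equation}
We have $\int_JR^2/(4t^2)\,dt=(1-\eta)bR/4$ and $(1+4\eta)(1-\eta)\ge1+2\eta$. So there is $T\in J$ with
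$$\frac{Z'(T)}{Z(T)}\le(1+4\eta)\frac{R^2}{4T^2}.$$
We fix this $T$.

\textbf{Step 3. The Hessian.} Observe that $\int(\partial_\tau f)\rho_\tau=Z'(T)/Z(T)$. Since $R/T\ge\eta b$ is large, Theorem \ref{thm:heat}(3) gives
\begin{equation}\label{eq:energy}
\int|\nabla f_\tau|^2\rho_\tau\le(1+7\eta)\frac{R^2}{4T^2}\quad\text{for }\tau\ge1.
\end{equation}
The same bound holds for $h_\tau$ when $\tau\le T-1$. Bochner's formula reads
$$(\partial_\tau-\Delta)(u|\nabla f|^2)=-2u\big(|\nabla^2f|^2+\Ric(\nabla f,\nabla f)\big).$$
Multiply it by $w_{T-\tau}/Z(T)$ and by exhausting cutoffs, and integrate over compact subintervals of $(0,T)$. The cutoff errors tend to zero by the gradient bounds in Step 1. We obtain
$$\int_0^T\!\!\int|\nabla^2f|^2\rho\le\frac{K_1^2}2+(n-1)\int_0^T\!\!\int|\nabla f|^2\rho\le nK_1^2+(n-1)(1+7\eta)\frac{R^2}{4T}.$$
As $T\le R$ and $R$ is large, the Cauchy--Schwarz inequality yields
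$$\int_0^T\|\nabla^2f_\tau\|_{L^2(\rho_\tau)}\,d\tau\le(1+4\eta)\sqrt{n-1}\,\frac R2.$$
Adding the same estimate for $h$ proves (3).

\textbf{Step 4. The endpoints.} By Jensen's inequality, $w_T\le1$, and \eqref{eq:Z},
$$\frac a2\int d_q\,\rho_0\le\log\int e^{ad_q/2}\rho_0\le\log\frac v{Z(T)}\le\frac{bR}2.$$
For $a\ge b/\eta$ this gives the first inequality in (4). The second is symmetric.

For the third, let $\phi=(1+d_q^2)^{1/2}$. Laplacian comparison gives $\Delta\phi\le C$ weakly. We test this against $\rho_0$, which is Lipschitz and decays together with its gradient as in (5). Since $\nabla\log\rho_0=-a\nabla d_q+\nabla h_0$, the bound \eqref{eq:energy} for $h_0$ gives
$$a\int\frac{d_q}{(1+d_q^2)^{1/2}}\,\rho_0\le C+\int|\nabla h_0|\rho_0\le C+b.$$
The mass of $\rho_0$ outside $B_1(q)$ is thus at most $\sqrt2(C+b)/a\le\eta$. Finally, take $K$ larger than $K_1$ and than the lower bound imposed on $R$.
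\end{proof}

\subsection{Proof of the Comparison Theorem}\label{subsec:comparison}

The dimension of the limit enters only through the next lemma.

\begin{lem}\label{lem:span}
In the setting of Theorem \ref{thm:comparison}, let $\delta>0$. There are $m$ and $K'$ such that for all large $i$ there are smooth functions $v^1,\dots,v^m$ on $M_i$ and a measurable set $\Omega\subset B_1(q_i)$ with the following properties:\\
(1) $|\nabla v^j|+|\Delta v^j|\le K'$ and $\vol(B_1(q_i)\setminus\Omega)\le\delta V(q_i)$;\\
(2) at each point of $\Omega$, some $k$ of the gradients $\nabla v^j$ have Gram matrix at least $\frac12I$.
\end{lem}

\begin{proof}
Let $(Y,y,\meas)$ be the limit and let $\delta_1>0$. Choose a compact set $S\subset B_1(y)$ of points with tangent cone $\R^k$, such that $\meas(B_1(y)\setminus S)<\delta_1$. Each $z\in S$ has a radius $r_z<1/10$ such that Theorem \ref{thm:limit}(3), with error $\delta_1$, applies to $B_{10r_z}(z_i)$ for $z_i\to z$ and $i$ large. By compactness and Vitali's lemma, there are finitely many disjoint balls $B_{r_z}(z)$ whose triples cover $S$.

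For large $i$, the corresponding balls $B_{4r_z}(z_i)$ cover $B_1(q_i)$ up to volume $2\delta_1V(q_i)$, and $\sum_zV(z_i,10r_z)\le CV(q_i)$. Normalize the harmonic functions on $B_{10r_z}(z_i)$ to vanish at $z_i$. Multiply them by a cutoff with bounded gradient and Laplacian that equals $1$ on $B_{4r_z}(z_i)$ and is supported in $B_{8r_z}(z_i)$. By Markov's inequality, the resulting functions satisfy (2) outside a subset of $B_1(q_i)$ of volume at most $C\delta_1V(q_i)$. Take $\delta_1=\delta/C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
Fix a small $\eta>0$, and let $K$ be given by Proposition \ref{prop:bridge}. Apply Lemma \ref{lem:span} with $\delta=\eta e^{-4K}$; we may assume $K'\ge2K$. Let $\epsilon'>0$ be small in terms of $n,\eta,K,m$, and let $L=L(n,\epsilon',K')$ be given by Theorem \ref{thm:variation}. None of these constants depends on $i$.

Fix a large $i$ and write $(M,q)=(M_i,q_i)$. By \eqref{eq:BG}, we may assume that $R=d(p,q)\ge K$. Take $T,f,h,\rho$ from Proposition \ref{prop:bridge}. Put $k'=k-3n\eta<n$ and define
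$$\Phi(\tau,\sigma)=\int[\ell]_\sigma\,\rho_\tau-k'\sigma,\qquad\Psi(\tau)=\inf_{\sigma\ge0}\Phi(\tau,\sigma).$$
By \eqref{eq:ell} and Proposition \ref{prop:bridge}(5), the function $\Phi(\cdot,\sigma)$ is continuous on $[0,T]$ and $C^1$ on $(0,T)$. Moreover,
$$\partial_\sigma\Phi=\int[\nu]_\sigma\,\rho_\tau-k'.$$
This tends to $n-k'>0$ as $\sigma\to\infty$, by dominated convergence. Hence the infimum is attained at some $\sigma(\tau)\ge0$. Whether or not $\sigma(\tau)=0$, we have
\begin{equation}\label{eq:window}
\int[\nu]_{\sigma(\tau)}\,\rho_\tau\ge k'.
\end{equation}

\textbf{Claim 1.} $\Psi(0)=\Phi(0,0)$.

On $B_1(q)$ we have $\rho_0\le e^{4K}/V(q)$. Together with Proposition \ref{prop:bridge}(4), this gives $\int_\Omega\rho_0\ge1-2\eta$. At a point of $\Omega$, let $W$ be the span of the $k$ gradients in Lemma \ref{lem:span}(2). The trace of the quadratic form $A_t$ on $W$ is at most $C\sum_j|A_t\nabla v^j|$. Every eigenvalue $\mu$ of $A_t$ satisfies $\mu\le1+|\mu^2-\mu|\le1+E_t$, so the trace on $W^\perp$ is at most $(n-k)(1+E_t)$. Therefore
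$$\nu_t\ge n-\tr A_t-E_t\ge k-CE_t-C\sum_j|A_t\nabla v^j|\quad\text{on }\Omega.$$
Since $\nu_t\ge0$ everywhere, Theorem \ref{thm:variation}(2) gives
$$\int[\nu]_\sigma\,\rho_0\ge k(1-2\eta)-Cm\epsilon'\ge k'$$
for every $\sigma\ge0$. Thus $\Phi(0,\cdot)$ is nondecreasing, and the claim follows.

\textbf{Claim 2.} $\Psi(0)-\Psi(T)\le(1+4\eta)\sqrt{(n-1)(n-k+4n\eta)}\,R+\eta R+CK^2$.

Let $X=\rho\nabla(f-h)$. For almost every $\tau$, Proposition \ref{prop:bridge}(2,3) shows that $\nabla X$ is integrable. For such $\tau$, Theorem \ref{thm:variation}(1) extends to $X$ by cutoffs. Indeed, $\ell_t$ grows at most linearly, while $X$ and $\dv X$ are $O(e^{-2nd_q})$. Using the symmetry of $A_t$, we obtain for all $\sigma$
\begin{equation}\label{eq:dPhi}
\partial_\tau\Phi=\int\Big(\langle[A]_\sigma,\nabla^2(f-h)\rangle+\langle[A]_\sigma\nabla f,\nabla f\rangle-\langle[A]_\sigma\nabla h,\nabla h\rangle\Big)\rho_\tau.
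\end{equation}
In particular, $|\partial_\tau\Phi|$ is bounded by an integrable function of $\tau$ that is independent of $\sigma$. So $\Psi$ is absolutely continuous. The function $\Phi(\cdot,\sigma(\tau))-\Psi$ has a minimum at $\tau$, and hence
$$\Psi'(\tau)=\partial_\tau\Phi(\tau,\sigma(\tau))$$
for almost every $\tau$.

Pointwise, $|A_t|^2\le\tr A_t+\sqrt n\,|A_t^2-A_t|\le n-\nu_t+\sqrt n\,E_t$. By \eqref{eq:window} and Theorem \ref{thm:variation}(2),
$$\int\big|[A]_{\sigma(\tau)}\big|^2\rho_\tau\le n-k'+\sqrt n\,\epsilon'\le n-k+4n\eta.$$
The first term of \eqref{eq:dPhi} is therefore at most $\sqrt{n-k+4n\eta}\,\|\nabla^2(f-h)\|_{L^2(\rho_\tau)}$ in absolute value. For $1\le\tau\le T-1$, Theorem \ref{thm:variation}(2) applies to $\phi=f_\tau$ and $\phi=h_\tau$, and bounds the other two terms by $2K\epsilon'\le\eta$. For the remaining $\tau$, they are bounded by $CK^2$. We integrate in $\tau$ and use Proposition \ref{prop:bridge}(3) and $T\le R$. This proves the claim.

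By \eqref{eq:ell}, we have $\ell_1\le[\ell]_0\le\ell_1+CL$. Claim 1, \eqref{eq:ell}, and Proposition \ref{prop:bridge}(4) now give
\begin{align*}
\Psi(0)=\Phi(0,0)&\ge-\log V(q)-C(1+\eta R),\\
\Psi(T)\le\Phi(T,0)&\le-\log V(p)+C(1+\eta R)+CL.
\end{align*}
Combining these with Claim 2,
$$\log\frac{V(p)}{V(q)}\le\Big((1+4\eta)\sqrt{(n-1)(n-k+4n\eta)}+C\eta\Big)R+C(K^2+L).$$
The coefficient of $R$ is at most $\theta_k+\epsilon$ when $\eta$ is small in terms of $n$ and $\epsilon$.
\end{proof}

\subsection{Ends and fundamental groups}

\begin{lem}\label{lem:thin}
For $\kappa'>\theta_2$ and $\delta>0$, there is $C_1=C_1(n,\kappa',\delta)\ge1$ with the following property. Let $q$ be the midpoint of a minimal geodesic $\gamma$ of length $2C_1$. If
$$V(p)>C_1e^{\kappa'd(p,q)}V(q)$$
for some $p\in M$, then $B_2(q)$ lies in the $\delta$-neighborhood of $\gamma$.
\end{lem}

\begin{proof}
Otherwise, there are counterexamples $(M_i,q_i,p_i,\gamma_i)$ with $C_1=i$. A subsequential limit of $(M_i,q_i)$ contains a line and a point off that line. By Theorem \ref{thm:limit}(1,2), its rectifiable dimension $k$ is at least $2$, so $\theta_k<\kappa'$. Theorem \ref{thm:comparison} gives $V(p_i)\le C_*e^{\kappa'd(p_i,q_i)}V(q_i)$ for all large $i$ in the subsequence. This is a contradiction once $i>C_*$.
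\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\kappa'=(\kappa+\theta_2)/2$ and $\delta>0$. We apply Lemma \ref{lem:thin} with $p=o$. For every ray $\gamma$ from $o$, it shows that
\begin{equation}\label{eq:thin}
B_2(\gamma(t))\subset B_\delta(\gamma)\quad\text{whenever}\quad t\ge R(\delta):=C_1+\frac{\log(C_1\Lambda)}{\kappa-\kappa'}.
\end{equation}
Put $R_0=R(1/2)$ and $U=\{d_o>R_0+1\}$.

Let $\mathcal E$ be an unbounded component of $U$. Minimal geodesics from $o$ to a divergent sequence in $\mathcal E$ subconverge to a ray $\gamma$ whose tail lies in $\mathcal E$. If $x\in U$ and $d(x,\gamma)\le1$, then a nearest point $\gamma(t)$ has $t\ge R_0$, so $d(x,\gamma)<1/2$ by \eqref{eq:thin}. Since $\mathcal E$ is connected, it lies in $B_{1/2}(\gamma)$. Hence $\mathcal E$ contains exactly one end. Applying \eqref{eq:thin} with $\delta\to0$ proves (2).

Every component of $U$ that meets $\{d_o\ge R_0+2\}$ contains a unit ball centered on the sphere $\{d_o=R_0+2\}$. By volume comparison, there are at most $Ce^{CR_0}$ such components. This proves (1). It also shows that the unbounded components of $U$ cover $M$ outside a compact set.

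For (3), we follow Sormani's argument \cite{Sor00} at unit scale. Suppose that $\pi_1(M)$ is not finitely generated, and let $q_i$ be the midpoints of the loops in Theorem \ref{thm:loops}(1). After passing to a subsequence, $d(q_i,\gamma)\to0$ for one ray $\gamma$ from $o$. Fix $s\in(0,1/4)$ and let $x_i=\gamma(R_i+s)$. For large $i$, we have $d(x_i,q_i)\le2s$.

The $i$th loop lifts to a minimal geodesic in the universal cover, with midpoint $\tilde q$. Let $y^\pm$ be its two points at distance $1$ from $\tilde q$. They project to points at distance $R_i-1$ from $o$. Choose a lift $\tilde x$ of $x_i$ with $d(\tilde x,\tilde q)\le2s$. Then $d(\tilde x,y^\pm)\ge1+s$, and Theorem \ref{thm:loops}(2) gives
$$2s\le C(2s)^{n/(n-1)}.$$
This is false for small $s$, which proves (3). The converse statement is Example \ref{ex:sharp}.
\end{proof}

\subsection{From the spectrum to volume decay}

The two estimates needed here are standard; compare \cite{Br84,LW01} for the first and \cite{AS94} for the second.

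\begin{proof}[Proof of Theorem \ref{thm:B}]
Choose $\kappa$ and $\lambda$ with $\theta_2^2<\kappa^2<4\lambda<4\ess(M)$. By the decomposition principle \cite{DL79}, there is $r$ such that $\lambda\int\phi^2\le\int|\nabla\phi|^2$ for all $\phi\in W^{1,2}(M)$ vanishing on $B_r(o)$. Let $\chi$ be a Lipschitz function that vanishes on $B_r(o)$ and equals $1$ outside $B_{r+1}(o)$. Since the volume is finite, we may take $\phi=\chi e^{\kappa\min\{d_o,j\}/2}$. This bounds $(\lambda-\kappa^2/4)\int\phi^2$ independently of $j$. Hence $\int e^{\kappa d_o}<\infty$. So $M$ has volume decay of rate $\kappa$, and Theorem \ref{thm:A} applies.

Now suppose that $\mu_1(M)\ge\lambda>\theta_2^2/4$, and put $\kappa=(\theta_2+2\sqrt\lambda)/2$. Let $\psi$ be a bounded $1$-Lipschitz function and let $F(s)=\fint_Me^{s\psi}$. The spectral gap, applied to $e^{s\psi/2}$, gives
$$F(s)\le\Big(1-\frac{s^2}{4\lambda}\Big)^{-1}F(s/2)^2\quad\text{for }|s|\le\kappa.$$
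We iterate this inequality and use $F(2^{-j}s)^{2^j}\to\exp(s\fint\psi)$. The product of the constants converges, so $F(\kappa)F(-\kappa)\le C(\lambda)$. Taking $\psi=\min\{d_o,j\}$ with $j\to\infty$, we get
$$V(x)V(o)\,e^{\kappa(d(o,x)-2)}\le C(\lambda)\vol(M)^2.$$
Theorem \ref{thm:A}(1) now applies with $\Lambda=C(\lambda)(\vol(M)/V(o))^2$.
\end{proof}

\section{A variation formula for the diagonal of the heat kernel}\label{sec:variation}

We first construct $A_t$ and prove Theorem \ref{thm:variation}(1). Part (2) then follows from two lemmas. One identifies $A_t$ on almost Euclidean balls, and the other shows that most balls are almost Euclidean. We write $D_t(x)=H_t(x,x)$.

\subsection{The exact formula}

\begin{proof}[Construction of $A_t$ and proof of Theorem \ref{thm:variation}(1)]
Fix $x\in M$ and $t\in(0,1]$. For $0<s\le t/2$, let $a=H_s(x,\cdot)$ and $b=H_{t-s}(x,\cdot)$, and put $F(s)=\int a\,Xb$. By the symmetry of $H_t$ and integration by parts,
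$$F(0+)=\tfrac12XD_t(x),\qquad F(t/2)=-\tfrac12\int H_{t/2}(x,\cdot)^2\,\dv X.$$
Integrating by parts again,
\begin{align*}
F'(s)&=\int\big(\Delta a\,Xb-a\,X\Delta b\big)\\
&=\int\big(\Delta a\,Xb+\Delta b\,Xa+a\,\Delta b\,\dv X\big)=\int\langle S^x_s,\nabla X\rangle,
\end{align*}
where
$$S_s^x=\big(\langle\nabla a,\nabla b\rangle+a\Delta b\big)g-da\otimes db-db\otimes da.$$
Consequently,
\begin{equation}\label{eq:duhamel}
-XD_t(x)=\int\langle N_t^x,\nabla X\rangle,\qquad N_t^x(z):=H_{t/2}(x,z)^2g+2\int_0^{t/2}S_s^x(z)\,ds.
\end{equation}
We define
$$A_t(z)=\int\frac{N_t^x(z)}{D_t(x)}\,dx.$$

Since $t/2\le t-s\le t$, Theorem \ref{thm:heat}(1) gives $b+\sqrt t\,|\nabla b|+t|\Delta b|\le CD_t(x)$ everywhere. It also gives $a+\sqrt s\,|\nabla a|\le C\mathcal G_s(z,x)$ at the point $z$. Thus
\begin{equation}\label{eq:kernel}
\frac{|N_t^x(z)|}{D_t(x)}\le C\mathcal G_{t/2}(z,x)+C\int_0^{t/2}\mathcal G_s(z,x)\,\frac{ds}{\sqrt{st}}.
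\end{equation}
By \eqref{eq:volume}, the integral defining $A_t$ converges absolutely and $|A_t|\le C$. Divide \eqref{eq:duhamel} by $D_t(x)$ and integrate in $x$. Fubini's theorem gives
$$\int\ell_t\,\dv X=-\int\frac{XD_t}{D_t}=\int\langle A_t,\nabla X\rangle.\qedhere$$
\end{proof}

\subsection{Almost Euclidean balls}

Fix a metric $d_{pGH}\le1$ for the pointed Gromov--Hausdorff topology on proper length spaces. For a point $x$ in such a space $Y$, put
$$\omega(x,r)=\min_{0\le k\le n}d_{pGH}\big((r^{-1}Y,x),(\R^k,0)\big).$$
This depends continuously on $(Y,x)$ and $r$.

\begin{lem}\label{lem:euclid}
For $\epsilon>0$ there is $\delta=\delta(n,\epsilon)\in(0,1)$ with the following property. If $r+\omega(z,r)\le\delta$ and $|\nabla\phi|+r|\Delta\phi|\le1$ on $B_{3r}(z)$, then
$$\fint_{B_r(z)}\big(E_{r^2}+|A_{r^2}\nabla\phi|\big)\le\epsilon.$$
\end{lem}

\begin{proof}
The endomorphisms $A_t$ and the functions $\nu_t$ are invariant under parabolic rescaling. They are also unchanged when the measure is multiplied by a constant. If the lemma fails, we may therefore assume that $t=1$, that $(M_i,z_i)\to(\R^k,0)$ as in Theorem \ref{thm:stability}, and that the functions $\phi_i$ converge uniformly. We use the renormalized measures and omit $i$ where possible.

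Let
$$A^0(z)=\frac1{D_1(z)}\int N_1^x(z)\,dx.$$
By Theorem \ref{thm:stability}(2), $D_1(x)/D_1(z)\to1$ locally uniformly. This ratio is at most $Ce^{Cd(x,z)}$. Hence \eqref{eq:kernel} and \eqref{eq:volume} show that $A_1-A^0\to0$ uniformly on $B_1(z_i)$.

We compute $A^0$ exactly. Put $\psi^x=H_{1/2}(x,\cdot)$ and
$$Q=\frac2{D_1}\int d\psi^x\otimes d\psi^x\,dx.$$
Differentiate the identity $\int H_s(x,z)H_{1-s}(x,z')\,dx=H_1(z,z')$ in $z$ and $z'$, and set $z'=z$. In the notation of the previous subsection, this gives for every $s$
$$\int da\otimes db\,dx=\tfrac12D_1Q,\qquad\int a\,\Delta b\,dx=\partial_tD_t|_{t=1}=-\tfrac12\nu_1D_1.$$
Also $\int(\psi^x)^2\,dx=D_1$. It follows that
\begin{equation}\label{eq:frozen}
A^0=g-Q+\tfrac12(\tr Q-\nu_1)g.
\end{equation}

The convex functions $t\mapsto\log D_t$ converge to $-\frac k2\log t$ plus a constant. Hence $\nu_1\to k$ uniformly on $B_1(z_i)$. Next consider the three functions
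$$|Q^2-Q|^2,\qquad(\tr Q-k)^2,\qquad|Q\nabla\phi_i-\nabla\phi_i|^2.$$
When expanded, each is a finite sum of terms. Each term is a power of $2/D_1$ times an integral, over at most four variables $x_j$, of a polynomial in the inner products of the $\nabla\psi^{x_j}$ and $\nabla\phi_i$. Theorem \ref{thm:stability}(3) applies along every convergent sequence of the parameters $x_j$. So the averages of these polynomials over $B_1(z_i)$ converge locally uniformly in the $x_j$. The contribution of distant $x_j$ is uniformly small, by Theorem \ref{thm:heat}(1).

The averages of the three functions therefore converge to their values on $\R^k$. There $Q$ is the identity, so all three limits are zero. All quantities involved are uniformly bounded. By \eqref{eq:frozen}, we have $A_1-(g-Q)\to0$ in $L^1(B_1(z_i))$. Hence the averages of $E_1$ and $|A_1\nabla\phi_i|$ tend to zero, a contradiction.
\end{proof}

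\subsection{Most balls are almost Euclidean}

For Ahlfors regular spaces, Hyde--Villa--Violo \cite{HVV} proved a stronger, Carleson type estimate. The weaker statement below needs no such assumption. Its proof uses the stopping rule from the proof of the ergodic theorem in \cite{KW82}.

\begin{lem}\label{lem:most}
For $\eta>0$ there is $L_0=L_0(n,\eta)$ such that for all $p\in M$, all $\sigma\ge0$, and all integers $L\ge L_0$,
$$\fint_{B_2(p)}\frac1L\int_\sigma^{\sigma+L}\omega(x,e^{-s})\,ds\,dx\le C\eta.$$
\end{lem}

\begin{proof}
We claim that there is $L_0$ such that every $(M,p)$ admits an integer $1\le l\le L_0$ with
\begin{equation}\label{eq:some_window}
\fint_{B_1(p)}\frac1l\int_0^l\omega(x,e^{-s})\,ds\,dx<\eta^2.
\end{equation}
Otherwise, compactness and the continuity of $\omega$ produce a limit space on which the left side is at least $\eta^2$ for every $l$. But $\omega(x,r)\to0$ as $r\to0$ for almost every $x$ in this space, by Theorem \ref{thm:limit}(1). Dominated convergence gives a contradiction.

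Call $x$ \emph{good at $s$} if $\int_s^{s+l}\omega(x,e^{-s'})\,ds'\le\eta l$ for some integer $1\le l\le L_0$, and \emph{bad at $s$} otherwise. For $s\ge0$, apply \eqref{eq:some_window} to the rescaled manifold $e^sM$. By Markov's inequality, the points that are bad at $s$ occupy at most a fraction $\eta$ of every ball of radius $e^{-s}$. By a covering argument, they occupy at most a fraction $C\eta$ of $B_2(p)$.

Fix $x$ and start at $s=\sigma$. If $x$ is good at $s$, advance by the corresponding $l$. If it is bad, advance by $1$. Stop on reaching or passing $\sigma+L$. Since $\omega\le1$,
$$\int_\sigma^{\sigma+L}\omega(x,e^{-s})\,ds\le\eta(L+L_0)+\#\{j\in\{0,\dots,L-1\}: x\text{ is bad at }\sigma+j\}.$$
Averaging over $x\in B_2(p)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:variation}(2)]
Put $F_t=E_t+|A_t\nabla\phi|$, so that $0\le F_t\le CK$. Let $\epsilon_1>0$ and take $\delta=\delta(n,\epsilon_1)$ from Lemma \ref{lem:euclid}. We apply that lemma to $\phi/K$. For all $z$ and all $r\le1$, we obtain
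$$\fint_{B_r(z)}F_{r^2}\le K\epsilon_1+CK\delta^{-1}\big(r+\omega(z,r)\big).$$
By Fubini's theorem and volume doubling,
$$\fint_{B_1(p)}F_{r^2}\le C\fint_{B_2(p)}\Big(\fint_{B_r(z)}F_{r^2}\Big)dz.$$
Set $r=e^{-s}$ and average over $s\in[\sigma,\sigma+L]$. For integers $L\ge L_0(n,\eta)$, Lemma \ref{lem:most} gives
$$\fint_{B_1(p)}[F]_\sigma\le CK\big(\epsilon_1+\delta^{-1}(L^{-1}+\eta)\big).$$
Cover $M$ by unit balls with multiplicity at most $C$. On each of them, $\rho$ varies by a factor of at most $e^{2K}$. Therefore
$$\int[F]_\sigma\,\rho\le CKe^{2K}\big(\epsilon_1+\delta^{-1}(L^{-1}+\eta)\big).$$
Choosing first $\epsilon_1$, then $\eta$, and then $L$ makes the right side at most $\epsilon$.
\end{proof}

\appendix

\section{Sharpness of the rates}\label{sec:examples}

The examples are warped products with a flat torus $\T^m$. Suppose that the base is locally a flat product with a coordinate $t$, and that the warping function $\varphi$ depends only on $t$. Write $\psi=-\varphi'/\varphi$. The eigenvalues of the Ricci tensor are then
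$$-m(\psi^2-\psi')\ \text{ along }\partial_t,\qquad-(\psi^2-\psi')-(m-1)\psi^2\ \text{ along }\T^m,$$
and zero in the other directions. Put $\beta=\sqrt{(n-1)/m}$. We have $\Ric\ge-(n-1)$ as soon as
\begin{equation}\label{eq:warp}
0\le\psi\le\beta,\qquad\psi^2-\psi'\le\beta^2.
\end{equation}

\begin{exmp}\label{ex:model}
Let $1\le k<n$ and $m=n-k$. On $\R\times\R^{k-1}\times\T^m$, take $\varphi=e^{-\beta t}$. As $t\to\infty$, the pointed limit is $\R^k$, and the volume of a unit ball is comparable to $e^{-m\beta t}=e^{-\theta_kt}$. So $\theta_k$ cannot be lowered in Theorem \ref{thm:comparison}. For $k=n$, this is shown by $\R^n$.

Next let $m=n-2$, and take as base a half-infinite flat cylinder capped by a convex disc. Let $\varphi$ be constant near the cap, and let $\psi$ increase from $0$ to $\beta$ over a bounded interval. Then \eqref{eq:warp} holds and the volume is finite. Outside a compact set, $|\nabla t|=1$ and $\Delta t=-\theta_2$. Hence $\ess\ge\theta_2^2/4=(n-1)(n-2)/4$. The circle in the base does not shrink, so conclusion (2) of Theorem \ref{thm:A} fails.
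\end{exmp}

\begin{exmp}\label{ex:sharp}
Let $m=n-2$ and $0<\kappa<\theta_2=m\beta$. Choose $\kappa/m<\beta_2<\beta_1<\beta$.

Fix a pair of pants $P$ with a metric of curvature at least $-1$ that is a flat product near its three boundary circles, all of the same length. Such a metric is obtained by scaling up any metric with this boundary behavior. Join copies $P_1,P_2,\dots$ of $P$ in a chain by flat cylinders of length $l$. Attach a half-infinite flat cylinder to each of the remaining boundary circles. The resulting complete surface $\Sigma$ has infinitely many ends, a free fundamental group of infinite rank, and at most quadratic area growth.

Define $\varphi\le1$ on $\Sigma$ as follows. It is constant on each $P_j$ and equals $1$ on $P_1$. On each cylinder, let the coordinate $t$ increase away from $P_1$. Choose a smooth $\psi$ that vanishes near the boundary and satisfies
$$0\le\psi\le\beta_1,\qquad|\psi'|\le\beta^2-\beta_1^2.$$
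We can arrange that $\psi=\beta_1$ at distance more than $l_0$ from the boundary, with $l_0$ independent of $l$. Then \eqref{eq:warp} holds on the cylinders. Over each $P_j$, the warped product is a Riemannian product. Hence $M=\Sigma\times_\varphi\T^m$ is complete with $\Ric\ge-(n-1)$.

From $P_j$ to $P_{j+1}$, the function $\log\varphi$ drops by at least $\beta_1(l-2l_0)$. The distance from a fixed point $\bar o\in P_1$ increases by at most $l+\operatorname{diam}P$. For $l$ large, it follows that $\varphi=O(e^{-\beta_2d_\Sigma(\bar o,\cdot)})$ on all of $\Sigma$. The torus fibers have bounded diameter. Thus for $o$ above $\bar o$,
$$\vol(M\setminus B_r(o))=O(r^2e^{-m\beta_2r})=O(e^{-\kappa r}).$$
The manifold $M$ has infinitely many ends, and $\pi_1(M)=\pi_1(\Sigma)\times\mathbb Z^{n-2}$ is not finitely generated.
\end{exmp}

\end{document}
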